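\documentclass[10pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb,mathrsfs,esint,a4wide}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\diw}{\mathrm{div}\,}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Sing}{\textup{Sing}}
\newcommand{\Reg}{\textup{Reg}}
\newcommand{\eps}{\varepsilon}

\title[Canonical neighbourhoods in obstacle problems]{Canonical neighbourhoods for classical obstacle problems and one-sided curvature estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in every dimension, the regular part of the free boundary in the classical obstacle problem can degenerate in only one way: after an affine rescaling, the coincidence set approaches an ellipsoid, a paraboloid, or a cylinder over one of these. This holds near singular points of every stratum, for coefficients in $W^{1,p}$, $p>n$. For smoother coefficients we deduce that the mean curvature of the free boundary is bounded from below uniformly up to the singular set, and that regions of high curvature are asymptotically convex. Along the way we classify the global solutions of the thin obstacle problem with subcubic growth.
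\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

The purpose of this paper is to describe the regular part of the free boundary in classical obstacle problems uniformly up to the singular set. Let $\Omega\subset\R^n$, $n\geq2$, be open and bounded. By a \emph{solution} we mean a minimizer $u$ of
\[
\mathscr{E}(v):=\int_\Omega\big(\langle\A(x)\nabla v,\nabla v\rangle+2f(x)v\big)\,dx
\]
among the nonnegative functions with the same boundary values, so that
\begin{equation}\label{e:pde}
\diw(\A\nabla u)=f\chi_{\{u>0\}},\qquad u\geq0 .
\end{equation}
We always assume that
\begin{itemize}
\item[(H1)] $\A\in W^{1,p}(\Omega;\R^{n\times n})$ with $n<p<\infty$; we set $\alpha:=1-\frac np$;
\item[(H2)] $\A$ is symmetric, and $\lambda_0^{-1}\Id\leq\A\leq\lambda_0\Id$ for some $\lambda_0\geq1$;
\item[(H3)] $f\in C^{0,\alpha}(\Omega)$, and $f\geq c_0$ for some $c_0>0$.
\end{itemize}
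For the statements on curvatures we add
\begin{itemize}
\item[(H4)] $\A\in C^{2,\alpha}(\Omega;\R^{n\times n})$ and $f\in C^{1,\alpha}(\Omega)$.
\end{itemize}
We treat two cases in parallel: the \emph{Sobolev case} (H1)--(H3), in which $\gamma:=2+\alpha$, and the \emph{smooth case} (H1)--(H4), in which $\gamma:=3$. A compact set $K\subset\Omega$ is fixed throughout. Constants may depend on $n$, $p$, $\dist(K,\partial\Omega)$ and the bounds in the hypotheses, but not on the solution.

Let $\Lambda_u:=\{u=0\}$ and $\Gamma_u:=\partial\Lambda_u\cap\Omega$. Focardi, Geraci and Spadaro \cite{FGS} proved that Caffarelli's decomposition $\Gamma_u=\Reg(u)\cup\Sing(u)$ holds under (H1)--(H3). Near a point $x\in\Reg(u)$ the free boundary is a $C^1$ hypersurface, with unit normal $\nu$ pointing into $\{u>0\}$, and the blow-up of $u$ at $x$ is
\[
h_x(z):=\frac{f(x)}{2\langle\A(x)\nu(x),\nu(x)\rangle}\,\langle z,\nu(x)\rangle_+^2 .
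\]
We measure the quality of a point $x\in\Reg(u)\cap K$ by
\[
k_u(x):=\sup\Big\{\frac{|u(x+z)-h_x(z)|}{|z|^\gamma}:\ \langle z,\nu(x)\rangle>0,\ |z|<\tfrac12\dist(K,\partial\Omega)\Big\}.
\]
This number is finite, but it is not bounded a priori. In the smooth case it controls the one-sided third derivatives of $u$ at $x$, and hence the second fundamental form of $\Gamma_u$: $|\II(x)|\leq Ck_u(x)$.

A \emph{model quadric} is a set congruent to $E'\times\R^{n-m}$, where $2\leq m\leq n$ and $E'\subset\R^m$ is a solid ellipsoid or a solid elliptic paraboloid. In particular half-spaces and slabs are excluded. We say that closed sets $E_j$ \emph{converge} to a closed set $E$ if every compact subset of the interior of $E$ is eventually contained in $E_j$, and every compact subset of $\R^n\setminus E$ is eventually disjoint from $E_j$. Finally, we set $\LL(x):=f^{-1/2}(x)\A^{1/2}(x)$.

\begin{theorem}[Canonical neighbourhoods]\label{t:main}
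In either case, let $u_j$ be solutions and let $x_j\in\Reg(u_j)\cap K$ satisfy $k_{u_j}(x_j)\to\infty$. Then, along a subsequence, there are $r_j\to0$, $\tau_j\in(0,1]$ and rotations $O_j$ such that the sets
\[
E_j:=\big\{(y,s)\in\R^{n-1}\times\R:\ x_j+r_j\LL(x_j)O_j(y,\tau_js)\in\Lambda_{u_j}\big\}
\]
converge to a model quadric $E$. In a fixed neighbourhood of the origin the boundaries $\partial E_j$ are graphs, tangent to $\{s=0\}$ at $0$, which converge to $\partial E$ in $C^1$, and in $C^2$ in the smooth case.

The coefficients may depend on $j$, provided the hypotheses hold uniformly.
\end{theorem}

Let $\kappa_1\leq\dots\leq\kappa_{n-1}$ be the principal curvatures of $\Reg(u)$, with the sign that makes them nonnegative when $\Lambda_u$ is convex, and let $H:=\sum_i\kappa_i$.

\begin{theorem}[Curvature estimates]\label{t:curv}
Assume (H1)--(H4). For every solution $u$, the following hold on $\Reg(u)\cap K$:
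\begin{itemize}
\item[(i)] $H\geq-C$, and more precisely $|\II|\leq2H+C$;
\item[(ii)] $\kappa_1\geq-\eps H-C_\eps$ for every $\eps>0$.
\end{itemize}
For $\Delta u=\chi_{\{u>0\}}$ in $B_1$ and $K=\overline B_{1/2}$, the constants depend only on $n$ and $\eps$.
\end{theorem}

The stretching factor $\tau_j$ cannot be dispensed with, and for $n\geq3$ item (ii) is false with $\eps=0$ (see Remarks~\ref{r:stretch} and \ref{r:hole}). Our constants come from compactness arguments and are not explicit.

The decomposition of the free boundary is due to Caffarelli \cite{Caf77,Caf98}. Through the formulas of Weiss \cite{Weiss} and Monneau \cite{Mon03} it was extended to Sobolev coefficients in \cite{FGS}, and to H\"older coefficients in \cite{AF}. The singular set itself is by now well understood \cite{CSV,FS,FZ}, and it is empty for almost every member of a monotone family if $n\leq4$ \cite{FRS} or $n=5$ \cite{Kim}. Much less is known about the regular part near the singular set. In the plane, Schaeffer \cite{Sch} proved a one-sided bound on the curvature, and Sakai \cite{Sak} gave a complete description for analytic data; both use complex analysis. The question whether the mean curvature is bounded on one side in higher dimensions goes back, as far as we know, to Monneau \cite{Mon01,Mon03}. The closest result to Theorem~\ref{t:main} is that of Eberle, Shahgholian and Weiss \cite{ESW}, who described the coincidence set, for the Laplacian, near singular points whose blow-up vanishes only on a line. Our statements are modelled on the convexity estimates and the structure theory for mean convex mean curvature flow \cite{HS,White,HK}.

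Eberle, Figalli and Weiss \cite{EFW} proved that coincidence sets of global solutions are quadrics, whenever they have interior points. We use their theorem, but it gives no information when $\Lambda_u$ is a thin layer, because every isotropic limit of the free boundary may then be flat. The linearization in that regime is the thin obstacle problem \cite{FS}, which has many global solutions with non-convex geometry. Two things have to be proved. First, solutions of cubic or higher growth are never responsible for the degeneration. This follows from a quasi-monotonicity property of the flatness (Proposition~\ref{p:growth}), which combines the freezing argument of \cite{FGS}, the frequency gap of Franceschini and Savin \cite{FrSa}, and a version of the cubic monotonicity formula of \cite[Section~5]{FRS} at points which need not be singular. Second, the remaining solutions are quadrics as well.

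Write $x=(y,x_n)$ and $\Pi:=\{x_n=0\}$. A \emph{thin solution} is a continuous superharmonic function $q$ on $\R^n$ which is nonnegative on $\Pi$ and harmonic outside $\Lambda'_q:=\Pi\cap\{q=0\}$.

\begin{theorem}\label{t:thin}
Let $q$ be a thin solution, even in $x_n$, with $|q(x)|\leq C(1+|x|)^\sigma$ for some $\sigma<3$. Then either $q$ is a harmonic polynomial, or there is a convex polynomial $Q$ on $\R^{n-1}$, of degree at most two and with $\inf Q<0$, such that $q$ is the function $q_Q$ in \eqref{e:qQ}. In the latter case
\begin{equation}\label{e:hertz}
\Lambda'_q=\{Q\leq0\}\times\{0\},\qquad \partial_nq(y,0^+)=-\sqrt{-Q(y)}\quad\text{on }\Lambda'_q .
\end{equation}
\end{theorem}

For bounded contact sets this is due to Eberle, Ros-Oton and Weiss \cite{ERW} and to Eberle and Yu \cite{EY}. We are not aware of a proof in the unbounded case. Ours starts with the reduction used in \cite{EFW}, and then replaces sharp expansions at infinity by the invariance of domain.

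The paper is organized as follows. Section~\ref{s:prel} collects preliminary facts. Theorem~\ref{t:thin} is proved in Section~\ref{s:thin}, and the estimates on the flatness in Section~\ref{s:flat}. Section~\ref{s:fb} contains the proofs of Theorems~\ref{t:main} and \ref{t:curv}.

\section{Preliminaries}\label{s:prel}

We write $\|v\|_r:=\sup_{B_r}|v|$ and $u_r(x):=r^{-2}u(rx)$. For a solution $u$ in $B_2$ we set
\[
\delta(u):=\|\nabla\A\|_{L^p(B_2)}+[f]_{C^{0,\alpha}(B_2)}
\qquad\text{or}\qquad
\delta(u):=\|\nabla\A\|_{C^{1,\alpha}(B_2)}+\|\nabla f\|_{C^{0,\alpha}(B_2)}
\]
in the Sobolev and in the smooth case, respectively. Thus $\delta(u_r)\leq r^{\gamma-2}\delta(u)$ for $r\leq1$. We call $u$ \emph{normalized} if
\[
0\in\Gamma_u,\qquad\A(0)=\Id,\qquad f(0)=1,\qquad\delta(u)\leq\eps_0,
\]
where $\eps_0=\eps_0(n,p)<\frac14$ is the small constant of Lemma~\ref{l:flat} below. If $u$ is a solution in $\Omega$ and $x_0\in\Gamma_u\cap K$, then $u(x_0+\LL(x_0)\,\cdot)$ is normalized after a rescaling by a fixed factor. Constants relative to normalized solutions depend only on $n$ and $p$.

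\begin{proposition}[{\cite[Sections~2 and 3]{FGS}, \cite{BH}}]\label{p:basic}
Let $u$ be normalized and $r\leq1$. Then $\|u_r\|_{W^{2,p}(B_1)}\leq C$, $u\leq C\,\dist^2(\cdot,\Gamma_u)$ in $B_{1/2}$, and for some $\vartheta>0$
\begin{equation}\label{e:nondeg}
\sup_{B_r(x)}u\geq\vartheta r^2\qquad\text{for all }x\in B_1\cap\overline{\{u>0\}} .
\end{equation}
Moreover $\Delta u=\chi_{\{u>0\}}+F$, where
\begin{equation}\label{e:F}
F:=(f-1)\chi_{\{u>0\}}-(\A-\Id):\nabla^2u-\langle\diw\A,\nabla u\rangle,\qquad
\Big(\fint_{B_r}|F|^p\Big)^{1/p}\leq C\delta(u)\,r^{\gamma-2}.
\end{equation}
\end{proposition}

Hence, if the $u_j$ are normalized and $r_j\to0$, a subsequence of $(u_j)_{r_j}$ converges in $C^1_{loc}$ to a \emph{global solution} $U$: that is, $U\geq0$, $\Delta U=\chi_{\{U>0\}}$ in $\R^n$, and $0\in\Gamma_U$.

\begin{theorem}[{\cite{Caf98}, \cite{EFW}}]\label{t:EFW}
A global solution $U$ is either a quadratic form, or all its free boundary points are regular and $\Lambda_U$ is a half-space, a slab or a model quadric.
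\end{theorem}

We need the classical regularity of flat free boundaries with linear dependence on the flatness (cf.\ \cite{KN,Mon09}).

\begin{lemma}\label{l:flat}
Let $v$ solve \eqref{e:pde} in $B_1$ with the coefficients of a normalized solution $u$, and set $\delta:=\delta(u)$. Assume that $0\in\Gamma_v$ and that
\[
\big\|v-\tfrac12(\langle e,x\rangle-b)_+^2\big\|_1\leq\tau\leq\eps_0\qquad\text{for some }|e|=1,\ b\in\R .
\]
Then $0$ is regular. If $\nu(0)=e_n$, then
\begin{equation}\label{e:flat}
\big|v(x)-\tfrac12(x_n)_+^2\big|\leq C(\tau+\delta)|x|^\gamma\quad\text{in }B_1,
\end{equation}
and $\{v>0\}$ coincides in $B_{1/4}$ with $\{x_n>g(y)\}$, where $\|g\|_{C^{1,\alpha}}\leq C(\tau+\delta)$. In the smooth case $\|g\|_{C^{2,\alpha}}\leq C(\tau+\delta)$.
\end{lemma}

\begin{proof}
We claim that there are $\lambda,c\in(0,1)$ such that, if $\tau\leq c$ and $\delta\leq c\tau$, then $v_\lambda$ satisfies the hypothesis with $\lambda^\alpha\tau$ in place of $\tau$.

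Consider sequences with $\tau_j\to0$ and $\delta_j/\tau_j\to0$. Since $0\in\Gamma_{v_j}$, \eqref{e:nondeg} gives $b_j\to0$. After a rigid motion the reference solution is $h=\frac12(x_n)_+^2$. Let $w_j:=(v_j-h)/\tau_j$. Kato's inequality gives $\Delta|w_j|\geq-|F_j|/\tau_j$, and the right hand side tends to zero in $L^p(B_{1/2})$. For large $j$ we have $w_j=0$ on any compact subset of $\{x_n<0\}$, by \eqref{e:nondeg}, and $\Delta w_j=F_j/\tau_j$ on any compact subset of $\{x_n>0\}$. Comparison with harmonic functions in $B_{1/2}\cap\{x_n>-t\}$, with $t\downarrow0$, yields $|w_j|\leq C(x_n)_++o(1)$ in $B_{1/4}$. So a subsequence converges uniformly in $B_{1/4}$ to a function which is harmonic for $x_n>0$ and vanishes for $x_n\leq0$. This function equals $(x_n)_+\ell(y)+O(|x|^3)$, with $\ell$ affine and with dimensional bounds. As $h+\tau_j(x_n)_+\ell(y)$ is within $O(\tau_j^2)$ of a function $\frac12(\langle e,x\rangle-b)_+^2$, the claim follows by choosing $\lambda$ with $C\lambda<\lambda^\alpha$.

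Iterating the claim, starting from $\tau+\delta/c$, proves \eqref{e:flat} with exponent $2+\alpha$. The same applies at every point of $\Gamma_v\cap B_{1/2}$, since renormalizing the coefficients there changes $\tau$ by at most $C\delta$. All these points are thus regular. Comparing the expansions at two of them gives $|\nu(x)-\nu(x')|\leq C(\tau+\delta)|x-x'|^\alpha$, whence the $C^{1,\alpha}$ estimate for $g$.

In the smooth case we use the Legendre transform of \cite{KN}. The derivatives $\partial_iv$ vanish on the graph of $g$, so by Schauder's estimates $v$ is uniformly $C^{2,\alpha}$ up to it. By interpolation, $\partial_{nn}v\geq\frac12$ above the graph. The function $V(y,t):=\max_{x_n}(tx_n-v)$, $t\geq0$, vanishes for $t=0$ and solves a uniformly elliptic equation with $C^{1,\alpha}$ structure. It is therefore uniformly $C^{3,\alpha}$. The function $t^2/2$ solves the same equation for $\A=\Id$, $f=1$. Hence $V-t^2/2$ solves a linear elliptic equation with $C^{1,\alpha}$ coefficients and with right hand side of size $C\delta$ in $C^{1,\alpha}$. It is bounded by $C(\tau+\delta)$, so its $C^{3,\alpha}$ norm is too. Since $g=\partial_tV(\cdot,0)$, the bound on $g$ follows. Finally $V-t^2/2$ vanishes to second order at $0$, and $v=\max_{t\geq0}(tx_n-V)$ gives \eqref{e:flat} with $\gamma=3$.
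\end{proof}

We turn to thin solutions. The odd part in $x_n$ of a thin solution is harmonic, and the even part is again a thin solution. The following facts are proved in \cite{AC,ACS,GP}, except for the absence of homogeneities in $(2,3)$, which is \cite[Theorem~1]{FrSa}, and the statement on degree three, which is in \cite[Section~5]{FRS}.

\begin{proposition}\label{p:thin}
Let $q\not\equiv0$ be an even thin solution.
\begin{itemize}
\item[(i)] $q$ is $C^{1,1/2}$ on $\{x_n\geq0\}$, with local estimates in terms of its $L^2$ norm.
\item[(ii)] Almgren's frequency of $q$ at any point of $\Pi$ is nondecreasing in the radius, and it is constant only if $q$ is homogeneous about that point. It is at least $\frac32$ at boundary points of $\Lambda'_q$ in $\Pi$.
\item[(iii)] If $|q|\leq C(1+|x|)^\sigma$, then the frequency at infinity $\lambda$ is at most $\sigma$, and $|q|\leq C'(1+|x|)^\lambda$. As $R\to\infty$, the functions $q(R\,\cdot)/\|q(R\,\cdot)\|_{L^2(\partial B_1)}$ subconverge to nonzero $\lambda$-homogeneous thin solutions.
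\item[(iv)] If $q$ is homogeneous of degree $\lambda\in[\frac32,3)$, then either $q=c\,\mathrm{Re}(\langle e,y\rangle+i|x_n|)^{3/2}$ with $c>0$, or
\[
q=P_S:=\tfrac12\langle Sy,y\rangle-\tfrac12(\mathrm{tr}\,S)\,x_n^2\qquad\text{with } S\geq0 .
\]
If $q$ is homogeneous of degree $3$, then $q=0$ on $\Pi$.
\end{itemize}
\end{proposition}

\section{Global solutions of the thin obstacle problem}\label{s:thin}

\subsection{Quadric solutions}
The following is a variant of the classical formula for the potential of an ellipsoid \cite{Kel}. Let $Q(y)=\langle By,y\rangle+\ell(y)$ with $B\geq0$, $\ell$ affine and $\inf Q<0$. For $s>0$ set
\[
G_s(x):=\min_{z\in\R^{n-1}}\Big(Q(z)+\frac{|y-z|^2+x_n^2}s\Big),\qquad
\omega(s):=\big(s\det(\Id+sB)\big)^{-1/2},
\]
and define
\begin{equation}\label{e:qQ}
q_Q(x):=\frac14\int_0^\infty\Big(\big(G_s(x)\big)_+\,\omega(s)-x_n^2\,s^{-3/2}\Big)\,ds .
\end{equation}

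\begin{lemma}\label{l:qQ}
The function $q_Q$ is an even thin solution satisfying \eqref{e:hertz}, and
\begin{equation}\label{e:lapqQ}
\Delta q_Q=-2\sqrt{(-Q)_+}\;\mathcal H^{n-1}\llcorner\Pi .
\end{equation}
For every $S\geq0$, $S\neq0$, there is $B\geq0$ with $\ker B=\ker S$ such that, for each $\ell$ with $\inf Q<0$,
\begin{equation}\label{e:qQgrowth}
|q_Q(x)-P_S(x)|\leq C(1+|x|)^{3/2}.
\end{equation}
Here $C$ is locally bounded in $\ell$, and $q_Q$ depends continuously on $\ell$.
\end{lemma}

\begin{proof}
Locally in $x$, the integrand is $O(s^{-1/2})$ for small $s$, and $G_s<0$ for large $s$. So $q_Q$ is continuous in $x$ and $\ell$. On $\Pi$ it is nonnegative and vanishes exactly on $Z:=\{Q\leq0\}\times\{0\}$.

The function $G_s$ is a convex polynomial with negative infimum. Its quadratic part is
$G_s^0=\langle B(\Id+sB)^{-1}y,y\rangle+x_n^2/s$, and
\[
\partial_sG_s=-\tfrac14|\nabla G_s|^2,\qquad \omega'=-\tfrac14\,\omega\,\Delta G_s .
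\]
For $x\notin Z$, the function $s\mapsto G_s(x)$ has a unique zero $\zeta(x)>0$, and $\nabla\zeta=4\nabla G_\zeta/|\nabla G_\zeta|^2$. Hence, for $\eps<\zeta(x)$,
\[
\Delta\Big(\frac14\int_\eps^{\zeta(x)}G_s\,\omega\,ds-\frac{x_n^2}{2\sqrt\eps}\Big)
=\big(\omega(\eps)-\omega(\zeta)\big)+\omega(\zeta)-\eps^{-1/2}=O(\sqrt\eps).
\]
Thus $q_Q$ is harmonic outside $Z$. If $Q(y)\leq0$, the substitution $s=x_n^2t$ gives
\[
\lim_{x_n\to0}\frac{q_Q(y,x_n)}{|x_n|}=\frac14\int_0^\infty\big((Q(y)+t^{-1})_+\,t^{-1/2}-t^{-3/2}\big)\,dt=-\sqrt{-Q(y)} .
\]
The set $\{Q=0\}\times\{0\}$ is a manifold of codimension two, so it is removable. This proves \eqref{e:hertz} and \eqref{e:lapqQ}.

Let $P$ be the quadratic form obtained by putting $G^0_s$ in place of $G_s$ in \eqref{e:qQ}, and let $s_0:=1+|x|$. Then $|(G_s)_+-G_s^0|\leq Cs_0$ for $s\leq s_0$. For $s\geq s_0$, testing the minimum with a point where $Q\leq0$ shows that both terms are at most $Cs_0^2/s$. Since $\omega\leq s^{-1/2}$, we get $|q_Q-P|\leq Cs_0^{3/2}$. So $P$ is a blow-down of $q_Q$, and
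\[
P=P_{S(B)},\qquad S(B):=\frac12\int_0^\infty B(\Id+sB)^{-1}\omega(s)\,ds .
\]
It remains to solve $S(B)=S$. As $S(tB)=\sqrt t\,S(B)$, it suffices to do so up to a positive factor. Let $S_1,\dots,S_m$ be the positive eigenvalues of $S$, and take $B$ with the same eigenvectors and with positive eigenvalues $1/b_1,\dots,1/b_m$. The case $m=1$ is clear. For $m\geq2$, the positive eigenvalues of $S(B)$ are $-\sqrt{b_1\cdots b_m}\,\partial_i\Theta(b)$, where $\Theta(b):=\int_0^\infty(s\prod_l(b_l+s))^{-1/2}ds$. On the simplex $\{b_i>0,\ \sum_iS_ib_i=1\}$ the function $\Theta$ tends to $+\infty$ at the boundary. A minimum point provides the required $B$.
\end{proof}

\subsection{Classification}
If $q$ and $\tilde q$ are thin solutions, then $|q-\tilde q|$ is subharmonic. For $e\in\Pi$, the functions $(\partial_eq)_\pm$ are subharmonic as well. We shall use twice the following observation.

\begin{remark}\label{r:comp}
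Let $L$ be a subspace of codimension at least two. Let $v_j$ be continuous and locally uniformly bounded on $\R^n$, with $|v_j|$ subharmonic and $\inf_j\|v_j\|_R>0$ for some $R$. Suppose that $v_j$ is eventually harmonic near each compact subset of $\R^n\setminus L$. Then a subsequence converges in $L^1_{loc}$ to a \emph{nonzero} entire harmonic function. Indeed, $L$ is removable for bounded harmonic functions, and $\|v_j\|_R\leq C\fint_{B_{2R}}|v_j|$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{t:thin}]
Assume that $q$ is not harmonic. If $\Lambda_q'=\Pi$, odd reflection gives $q=-|x_n|T(y)$ with $T$ affine and nonnegative. So $T$ is constant and $q=q_Q$ with $Q=-T^2$. Otherwise we place the origin at a boundary point of $\Lambda'_q$ in $\Pi$. By Proposition~\ref{p:thin} the frequency at infinity is $\frac32$ or $2$. In the first case $q$ is homogeneous, and $q=q_Q$ with $Q$ linear. From now on it equals $2$. Constants in this proof may depend on $q$.

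\smallskip
\emph{Step 1: reduction.} As $R\to\infty$, the functions $q_R$ subconverge to polynomials $P_S$, where a priori $S\geq0$ might vanish. For $e\in\Pi$ the functional
\[
\Phi_e(R):=\frac1{R^4}\int_{B_R}\frac{|\nabla(\partial_eq)_+|^2}{|x|^{n-2}}\,dx\int_{B_R}\frac{|\nabla(\partial_eq)_-|^2}{|x|^{n-2}}\,dx
\]
is nondecreasing \cite{ACF}. It passes to the limit along blow-downs, because $v=(\partial_eq_R)_\pm$ satisfies $\Delta v^2=2|\nabla v|^2$, vanishes at $0$, and is bounded in $C^{0,1/2}_{loc}$. Thus $\Phi_e(\infty)=c_n|Se|^4$, which shows that $S$ is unique.

The normalized blow-downs of $q$ are nonzero polynomials $P_{S'}$. So some $\partial_eq$ changes sign, and then $\Phi_e(\infty)>0$. Therefore $S\neq0$. For $e\in\ker S$ we have $\Phi_e\equiv0$, so $\partial_eq$ does not change sign. A linear space of functions none of which changes sign has dimension at most one. After discarding variables on which $q$ does not depend, we are left with two cases:
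\begin{itemize}
\item[(a)] $\ker S=\{0\}$;
\item[(b)] $\ker S=\R e_1$, $\partial_1q\leq0$ and $\partial_1q\not\equiv0$.
\end{itemize}
Set $P:=P_S$ and $L:=\ker S\times\{0\}$. Since $S\neq0$, $L$ has codimension at least two. The contact set of $q_R$ eventually avoids any compact subset of $\R^n\setminus L$.

\smallskip
\emph{Step 2: $|q-P|\leq C(1+|x|)^{3/2}$.} Let $\mu:=-\Delta q$. We first show that $\mu(B_R)\leq CR^{n-3/4}$ for $R\geq1$. In case (a) this is clear, since $\Lambda_q'$ is bounded.

In case (b) let $v:=-\partial_1q$, so that $0\leq v\leq C(1+|x|)$. Suppose that $R^{-1/4}\|v\|_R$ is unbounded for $R\geq1$, and let $R_j\geq1$ maximize $\|v\|_R/(R^{1/4}+R^{3/2}/j)$. Then $R_j\to\infty$. The functions $v(R_j\,\cdot)/\|v\|_{R_j}$ are bounded by $\max\{R^{1/4},R^{3/2}\}$ on $B_R$ for $R\geq1/R_j$. By Remark~\ref{r:comp} they subconverge to a nonzero, nonnegative harmonic function vanishing at $0$, which is absurd. Hence, writing $x=(x_1,x')$,
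\[
|q(x)-q(0,x')|\leq CR^{5/4}\qquad\text{in }B_{2R}.
\]
We also have $|q(0,x')|\leq C(1+|x'|^2)$ everywhere, and $q(0,x')\geq c|x'|^2-C$ on $\Pi$. So, with $\rho:=CR^{5/8}$ and $R$ large, $\Lambda'_q\cap B_R$ is covered by $CR/\rho$ balls of radius $\rho$ centred on $L$, on whose doubles $|q|\leq C\rho^2$. Each has $\mu$-measure at most $C\rho^n$. As $n\geq3$, we get $\mu(B_R)\leq C\rho^2R^{n-2}=CR^{n-3/4}$.

Let $V$ be the Newtonian potential of $\mu$, where for poles outside $B_1$ we subtract from the kernel its first order Taylor polynomial at $x=0$. The bound on $\mu$ gives $\fint_{B_R}|V|\leq CR^{5/4}$. The harmonic function $q-P-V$ has mean modulus $o(R^2)$ on $B_R$, so it is affine. Since $|q-P|$ is subharmonic, the claim follows.

\smallskip
\emph{Step 3: solutions close to $P$ are determined by $n$ numbers.} Set
\[
[w]_\kappa:=\sup_{R\geq1}R^{-\kappa}\|w\|_R .
\]
Let $\mathscr N$ be the set of even thin solutions $\tilde q$ with $[\tilde q-P]_{3/2}<\infty$ and $[\tilde q-P]_2<\eta$. Let $\mathscr A$ be the $n$-dimensional space of affine functions of $y$, and let $\pi(\tilde q)$ be the $L^2(B_1)$ projection of $\tilde q-P$ onto $\mathscr A$. We claim that, for $\eta$ small,
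\begin{equation}\label{e:inj}
[q_1-q_2]_{3/2}\leq C\,|\pi(q_1)-\pi(q_2)|\qquad\text{for all }q_1,q_2\in\mathscr N .
\end{equation}
If not, there are $\eta_j\to0$ and multiples $w_j$ of such differences with $[w_j]_{3/2}=1$, whose projections onto $\mathscr A$ tend to zero. They are harmonic outside $\{\dist(x,L)\leq C\sqrt{\eta_j}(1+|x|)\}$. Choose $R_j\geq1$ with $\|w_j\|_{R_j}\geq\frac12R_j^{3/2}$, and apply Remark~\ref{r:comp}. If $R_j\to\infty$, the functions $R_j^{-3/2}w_j(R_j\,\cdot)$ subconverge to a nonzero harmonic function bounded by $|x|^{3/2}$. If $R_j$ is bounded, the $w_j$ subconverge to a nonzero even harmonic function of growth at most $\frac32$, that is, to a nonzero element of $\mathscr A$, with zero projection onto $\mathscr A$. Both conclusions are absurd.

\smallskip
\emph{Step 4: conclusion.} Let $B$ be given by Lemma~\ref{l:qQ}, and write $q^\ell$ for $q_Q$ with $Q=\langle By,y\rangle+\ell$. Define an open set $\mathscr O\subset\mathscr A$ and a closed set $\mathscr D\subset\mathscr A$ by
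\begin{align*}
\mathscr O&:=\{\ell:\inf Q<0\},&\mathscr D&:=\{\ell:P+\ell\geq0\text{ on }\Pi\}&&\text{in case (a)},\\
\mathscr O&:=\{\ell:\partial_1\ell<0\},&\mathscr D&:=\{\ell:\partial_1\ell\geq0\}&&\text{in case (b)}.
\end{align*}
Let $\mathscr W:=\{\ell:|\ell(0)|<t,\ |\nabla\ell|<t\}$, and note that $\mathscr W\setminus\mathscr D$ is connected. We take $t$ so small that $P+\ell\in\mathscr N$ for $\ell\in\mathscr W\cap\mathscr D$ in case (a), and that, by \eqref{e:inj},
\begin{equation}\label{e:proper}
[\tilde q-P]_{3/2}\leq\eta/2\qquad\text{whenever }\tilde q\in\mathscr N\text{ and }\pi(\tilde q)\in\mathscr W .
\end{equation}

By Step 2, after replacing $q$ with $q_R$ for a large $R$, we have $q\in\mathscr N$ and $\pi(q)\in\mathscr W$. Moreover $\pi(q)\notin\mathscr D$. In case (a), otherwise \eqref{e:inj} would give $q=P+\pi(q)$, which is harmonic. In case (b), $\partial_1\pi(q)$ is a positive multiple of $\int_{B_1}(1-|x|^2)\partial_1q<0$. The same reasoning applies to $q^\ell$ for $\ell\in\mathscr O$, and this family is invariant under rescaling. So the set
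\[
\mathscr U:=\{\pi(q^\ell):\ \ell\in\mathscr O,\ q^\ell\in\mathscr N\}
\]
meets $\mathscr W\setminus\mathscr D$.

The condition $q^\ell\in\mathscr N$ is open in $\ell$, by \eqref{e:qQgrowth}. On this open set the map $\ell\mapsto\pi(q^\ell)$ is continuous, and it is injective by \eqref{e:inj} and \eqref{e:lapqQ}. By invariance of domain, $\mathscr U$ is open.

We show that $\mathscr U$ is relatively closed in $\mathscr W\setminus\mathscr D$. Let $\ell_j\in\mathscr O$, $q^{\ell_j}\in\mathscr N$ and $\pi(q^{\ell_j})\to m\in\mathscr W\setminus\mathscr D$. By \eqref{e:proper}, along a subsequence $q^{\ell_j}\to\bar q\in\mathscr N$, and $\pi(\bar q)=m$. If $\ell_j$ accumulates at a point of $\mathscr O$, then $m\in\mathscr U$. Otherwise there are two possibilities, along a subsequence.
\begin{itemize}
\item $|\ell_j|\to\infty$. The measures \eqref{e:lapqQ} are locally bounded, so $\ell_j/|\ell_j|$ tends to a nonnegative affine function, hence to a positive constant. The contact sets then leave every ball, and $\bar q$ is harmonic.
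\item $\ell_j$ tends to a point of $\partial\mathscr O$. By \eqref{e:lapqQ}, $\bar q$ is harmonic in case (a), and $\Delta\bar q$ is independent of $x_1$ in case (b).
\end{itemize}
In case (a), both possibilities give $\bar q=P+m$, so $m\in\mathscr D$. In case (b), both show that $\partial_1\bar q$ is harmonic. It is nonpositive by \eqref{e:qQ}, hence constant, and the constant is zero because $\bar q\geq0$ on $\Pi$. Again $m\in\mathscr D$, a contradiction.

Therefore $\mathscr W\setminus\mathscr D\subset\mathscr U$. In particular $\pi(q)=\pi(q^\ell)$ for some $q^\ell\in\mathscr N$, and $q=q^\ell$ by \eqref{e:inj}.
\end{proof}

\section{Quasi-monotonicity of the flatness}\label{s:flat}

Let $\mathscr P:=\{\frac12(\langle e,x\rangle-b)^2:|e|=1,\ b\in\R\}$. For a normalized solution $u$ we define
\[
\phi(r)=\phi(u,r):=\min_{P\in\mathscr P}\|u-P\|_r ,
\]
and we denote by $P^r$ a minimizer. The function $\phi$ is continuous and nondecreasing, and $\phi(r)\leq Cr^2$. Put $\sigma:=2+\alpha$ in the Sobolev case and $\sigma:=\frac52$ in the smooth case. The goal of this section is the following estimate.

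\begin{proposition}\label{p:growth}
For every normalized solution and all $0<s\leq r\leq1$,
\[
\phi(r)\leq Cr^\gamma+C\Big(\frac rs\Big)^\sigma\phi(s).
\]
\end{proposition}

We record two elementary facts. First, $\|P^{2t}-P^t\|_R\leq C(R/t)^2\phi(2t)$ for $R\geq t$. Summing over dyadic scales, for $\kappa>2$ we get
\begin{equation}\label{e:chain}
\phi(t)\leq at^\kappa\ \text{ for all }t\in[r,R]\quad\Longrightarrow\quad\|u-P^r\|_R\leq C_\kappa\,aR^\kappa .
\end{equation}
Second, near $\frac12x_n^2$ the set $\mathscr P$ is a smooth manifold of polynomials, with tangent space
\[
\mathscr T:=\{x_n\ell(y):\ \ell\text{ affine}\}.
\]
This is also the space of odd harmonic polynomials of degree at most two.

\subsection{Linearization}
To a thin solution $q$, not necessarily even, we attach the closed set
\[
E(q):=\big\{(y,s):\ q(y,0)=0,\ \ -\partial_nq(y,0^-)\leq s\leq-\partial_nq(y,0^+)\big\}.
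\]
The first assertion below adapts an argument of Figalli and Serra \cite{FS}.

\begin{lemma}\label{l:lin}
Let $u_j$ be normalized and $r_j\to0$. Let $v_j$ be $(u_j)_{r_j}$ composed with a rigid motion which moves the origin by $o(1)$. Assume that $\tau_j\to0$, that $\delta(u_j)r_j^{\gamma-2}=o(\tau_j)$, and that
\[
w_j:=\tau_j^{-1}\big(v_j-\tfrac12x_n^2\big)
\]
is locally uniformly bounded. Then a subsequence of $w_j$ converges locally uniformly to a thin solution $q$, and the sets $\{(y,s):v_j(y,\tau_js)=0\}$ converge to $E(q)$.
\end{lemma}

\begin{proof}
By \eqref{e:F}, $\Delta v_j=\chi_{\{v_j>0\}}+F_j$ with $F_j/\tau_j\to0$ in $L^p_{loc}$. Let $\bar v_j\geq0$ solve $\Delta\bar v_j=\chi_{\{\bar v_j>0\}}$ in $B_R$, with boundary values $v_j$. Since $\Delta|v_j-\bar v_j|\geq-|F_j|$, we have $\|v_j-\bar v_j\|_R=o(\tau_j)$. So we may consider $\bar w_j:=(\bar v_j-\frac12x_n^2)/\tau_j$ instead of $w_j$.

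As $\bar w_j\Delta\bar w_j\geq0$, these functions are bounded in $W^{1,2}_{loc}(B_R)$. For $i<n$, the function $|\partial_i\bar w_j|=|\partial_i\bar v_j|/\tau_j$ is subharmonic, hence locally uniformly bounded. Averaging over horizontal discs of radius $\rho$ gives, locally,
\[
|\bar w_j(y,t)-\bar w_j(y,t')|\leq C\rho+C\rho^{(1-n)/2}|t-t'|^{1/2}.
\]
So the $\bar w_j$ are equicontinuous. They are superharmonic, nonnegative on $\Pi$, and harmonic where $\bar w_j>0$ or $|x_n|>C\sqrt{\tau_j}$. Hence any limit $q$ is a thin solution.

Now let $(y_j,s_j)\to(\bar y,\bar s)$. We must show that, for large $j$, $v_j(y_j,\tau_js_j)$ is positive if $(\bar y,\bar s)\notin E(q)$, and is zero if $(\bar y,\bar s)$ is an interior point of $E(q)$.

\smallskip
\emph{Exterior points.} The case $q(\bar y,0)>0$ is clear. By symmetry we may then assume that $q(\bar y,0)=0$, and that $c:=s+\partial_nq(\bar y,0^+)>0$ for some $s<\bar s$. The functions
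\[
z_j(y,t):=\tau_j^{-1}\big(v_j(y,t+\tau_js)-\tfrac12t^2\big)
\]
are nonnegative for $t=0$, and their Laplacians are bounded above by functions tending to zero in $L^p_{loc}$. They converge to $q+st$, which equals $ct+o(|y-\bar y|+t)$ for $t\geq0$. Given $\eps>0$, take a small upper half-ball of radius $\rho$ centred at $(\bar y,0)$. For large $j$, $z_j-ct$ is at least $-\eps\rho$ on its curved boundary, and nonnegative on its flat boundary. The maximum principle and the boundary gradient estimate give $z_j\geq(c-C\eps-o(1))\,t$ in the half-ball of radius $\rho/2$. For small $\eps$, evaluating at $(y_j,\tau_j(s_j-s))$ yields $v_j(y_j,\tau_js_j)>0$.

\smallskip
\emph{Interior points.} There are $c>0$ and $\rho\leq1$ such that $q+\bar sx_n\leq-2c|x_n|$ in $B_{2\rho}((\bar y,0))$. Moving the origin to $(y_j,\tau_js_j)$, we get
\begin{equation}\label{e:upper}
v_j\leq\tfrac12x_n^2-2c\tau_j|x_n|+o(\tau_j)\qquad\text{in }\overline B_\rho .
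\end{equation}
Let $V_j$ solve $\Delta V_j=-|F_j|$ in $B_\rho$ with $|V_j(x)|\leq o(\tau_j)|x|^{1+\alpha}$. It is obtained by subtracting from the Newtonian potential its first order Taylor polynomial. Fix $m=m(n,\alpha)$ such that $|x|^{1+\alpha}-m|x_n|^{1+\alpha}$ is superharmonic, and set
\[
\beta_j:=\tfrac12(|x_n|-c\tau_j)_+^2+\frac cm\,\tau_j\big(|x|^{1+\alpha}-m|x_n|^{1+\alpha}\big)+V_j+C_1\tau_j^{2+\alpha}.
\]
For large $j$ the first term dominates $c\tau_j|x_n|^{1+\alpha}$ where $|x_n|\geq2c\tau_j$. So $\beta_j\geq0$ for a suitable $C_1$. By \eqref{e:upper}, $\beta_j\geq v_j$ on $\partial B_\rho$. Moreover $\Delta\beta_j\leq1-|F_j|\leq\Delta v_j$ in $\{v_j>0\}$. Hence $v_j\leq\beta_j$ in $B_\rho$, and in particular $v_j\leq C\tau_j^{2+\alpha}$ in $B_{c\tau_j}$. By \eqref{e:nondeg}, $v_j(0)=0$ for large $j$.
\end{proof}

\subsection{Below the cubic order}
We set $\theta(r):=r^{-\sigma}\phi(r)$. The next lemma proves Proposition~\ref{p:growth} in the Sobolev case.

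\begin{lemma}\label{l:three}
There is $C_0$ such that every normalized solution satisfies
\[
\theta(r)\leq C_0\max\{\theta(s),\theta(1),\delta(u)\}\qquad\text{for }0<s\leq r\leq1 .
\]
\end{lemma}

\begin{proof}
Otherwise there are $u_j$, $s_j$ and maximum points $r_j$ of $\theta_j$ on $[s_j,1]$ such that
\[
\theta_j(r_j)>j\max\{\theta_j(s_j),\theta_j(1),\delta(u_j)\}.
\]
Since $\phi_j$ is nondecreasing, $r_j\to0$. Let $v_j:=(u_j)_{r_j}$ and $\tau_j:=\phi(v_j,1)$. Then $0<\tau_j\leq C$ and $\delta(u_j)r_j^{\gamma-2}\leq\tau_j/j$. We have $\phi(v_j,R)\leq\tau_jR^\sigma$ for $s_j/r_j\leq R\leq1/r_j$, and $\phi(v_j,R)\leq\tau_j/j$ for $R\leq s_j/r_j$. Therefore
\begin{equation}\label{e:allR}
\limsup_j\ \tau_j^{-1}\phi(v_j,R)\leq R^\sigma\qquad\text{for every }R>0 .
\end{equation}

Suppose that $\tau_j\geq c>0$ along a subsequence. Then $v_j$ subconverges to a global solution $U$ with $\phi(U,1)>0$ and $\phi(U,R)\leq CR^\sigma$. The blow-up of $U$ at $0$ belongs to $\mathscr P$, so $0$ is singular. By Theorem~\ref{t:EFW}, $U$ equals its blow-up, contradicting $\phi(U,1)>0$.

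Thus $\tau_j\to0$. The optimal polynomial for $v_j$ in $B_1$ is at most $\tau_j$ at the origin. So it becomes $\frac12x_n^2$ after a rigid motion which moves the origin by $o(1)$. By \eqref{e:chain} and Lemma~\ref{l:lin} we obtain a thin solution $q$ with $\|q\|_R\leq CR^\sigma$ for $R\geq1$. Its distance from $\mathscr T$ in $L^\infty(B_R)$ equals $1$ for $R=1$, and by \eqref{e:allR} it is at most $R^\sigma$ for every $R$.

The odd part of $q$ is harmonic and $\sigma<3$, so it belongs to $\mathscr T$. Hence the even part is nonzero, and it is bounded by $|x|^\sigma$ on all of $\R^n$. Its frequency is then at least $\sigma$ at $0$ and at most $\sigma$ at infinity. So it is homogeneous of degree $\sigma\in(2,3)$, against Proposition~\ref{p:thin}\,(iv).
\end{proof}

\subsection{The cubic order}
In the rest of the section we are in the smooth case. Applying Lemma~\ref{l:three} to $u_\rho$ gives
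\[
\theta(r)\leq C_0\max\{\theta(s),\theta(\rho),\delta(u)\rho^{1/2}\}\qquad\text{for }s\leq r\leq\rho\leq1 .
\]
We call a radius $r_*$ \emph{good} if $\theta(r_*)>C_0\max\{\theta(\rho),\delta(u)\rho^{1/2}\}$ for some $\rho\in[r_*,1]$. In that case, for $s\leq r_*$, the choice $r=r_*$ shows that the maximum above equals $\theta(s)$. Thus
\begin{equation}\label{e:good}
r_*\text{ good}\quad\Longrightarrow\quad\theta(r)\leq C_0\,\theta(s)\quad\text{for all }s\leq r\leq r_* .
\end{equation}

\begin{lemma}\label{l:cubic}
There is $M\geq2$ such that, with $\eta:=M^{-3}$, the following holds. Let $u$ be normalized, with $\phi(1)\leq\eta$ and $\delta(u)\leq\eta$, and let
\[
r_*:=\inf\{r\in(0,1]:\ \phi(t)\leq M\eta\,t^3\text{ for all }t\in[r,1]\}.
\]
If $r_*>0$, then $r_*$ is good.
\end{lemma}

\begin{proof}
Consider a sequence of counterexamples with $M\to\infty$; we omit the index. We have $\phi(r_*)=M\eta r_*^3\leq\eta$, so $r_*\to0$. Choose coordinates in which $P^{r_*}=\frac12x_n^2$. This can be done by moving the origin by at most $(2\phi(r_*))^{1/2}=o(r_*)$. By \eqref{e:chain}, the function $w:=u-\frac12x_n^2$ satisfies
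\begin{equation}\label{e:wcubic}
\|w\|_t\leq CM\eta\,t^3\qquad\text{for }r_*\leq t\leq\tfrac12 .
\end{equation}
By Lemma~\ref{l:lin}, with $\tau=M\eta r_*$, the functions $w(r_*\,\cdot)/\phi(r_*)$ subconverge to a thin solution $q$ of at most cubic growth.

We shall prove that $\|q\|_R\leq C_qR^2$ for $R\geq1$. This suffices. Indeed, for fixed $R$ and large $M$, the radius $\rho:=Rr_*$ then satisfies
\[
\theta(\rho)\leq2C_qR^{-1/2}\theta(r_*),\qquad\delta(u)\rho^{1/2}\leq R^{1/2}M^{-1}\theta(r_*).
\]
Taking first $R$ and then $M$ large shows that $r_*$ is good.

\smallskip
\emph{Step 1: test functions.} Let $\Psi:=\psi/|x|^{n+4}$, where $\psi$ is either a homogeneous harmonic cubic which is odd in $x_n$, or
\[
\psi_0(x):=|x_n|\Big(|y|^2-\frac{n-1}3\,x_n^2\Big).
\]
Away from the origin, $\Delta\Psi=0$ in the first case and $\Delta\Psi=2|y|^{-n-2}\mathcal H^{n-1}\llcorner\Pi$ in the second. In both cases $|\Psi|\leq C|x_n||x|^{-n-2}$. Moreover $\Psi$ is orthogonal, on every sphere $\partial B_t$, to linear functions and to $\mathscr T$. This follows from the orthogonality of spherical harmonics in the first case, and from parity in the second.

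Fix a smooth, radially nondecreasing function $\zeta$ with $\zeta=0$ in $B_{1/2}$ and $\zeta=1$ outside $B_1$. Let $\zeta^r:=\zeta(\cdot/r)$, and define
\[
I_\psi(w,r):=\int w\,\big(2\langle\nabla\zeta^r,\nabla\Psi\rangle+\Psi\Delta\zeta^r\big)\,dx=I_\psi\big(r^{-3}w(r\,\cdot),1\big).
\]
Integration in polar coordinates gives
\begin{equation}\label{e:Ihom}
I_\psi(v,1)=-(n+4)\int_{\partial B_1}v\,\psi\qquad\text{if $v$ is $3$-homogeneous}.
\end{equation}
For $r_*\leq r\leq\frac18$ we test $\Delta w$ with $\xi:=(\zeta^r-\zeta^{1/8})\Psi$. Since $w=u\geq0$ on $\Pi$, we find
\begin{equation}\label{e:mono}
I_\psi(w,r)\leq I_\psi(w,\tfrac18)+\int\xi\,(F-\chi_{\Lambda_u})\,dx .
\end{equation}

\smallskip
\emph{Step 2: the right hand side of \eqref{e:mono} is $O(\eta)$.} In $B_{1/2}$ we have $|u-P^1|\leq\eta$. By \eqref{e:wcubic}, $P^1-\frac12x_n^2$ is within $C(M\eta)^2\leq C\eta$ of $\mathscr T$. Hence $I_\psi(w,\frac18)=O(\eta)$.

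Let $r_*\leq t\leq\frac14$. Testing $\Delta w=F-\chi_{\Lambda_u}$ with a cut-off function, and using \eqref{e:F} and \eqref{e:wcubic}, we get $|\Lambda_u\cap B_t|\leq CM\eta\,t^{n+1}$. On $\Lambda_u\cap B_t$ we also have $x_n^2=-2w\leq CM\eta\,t^3$. Summing over dyadic annuli,
\[
\int_{\Lambda_u}|\xi|\leq C(M\eta)^{3/2}\sum_{t\text{ dyadic}}t^{1/2}\leq C\eta .
\]
Next we rewrite \eqref{e:F} as
\[
F=\big[f-a_{nn}-(\diw\A)_n\,x_n\big]-(f-1)\chi_{\Lambda_u}-(\A-\Id):\nabla^2w-\langle\diw\A,\nabla w\rangle ,
\]
where $a_{nn}=\langle\A e_n,e_n\rangle$. The bracket is a linear function plus $O(\eta r_*+\eta|x|^{1+\alpha})$, and the linear function integrates to zero against $\xi$. For $r_*\leq t\leq\frac18$, the interior $W^{2,2}$ estimate and the bound on $|\Lambda_u\cap B_{2t}|$ give
\[
\fint_{B_t}\big(|\nabla^2w|^2+t^{-2}|\nabla w|^2\big)\leq Ct .
\]
So the last three terms of $F$ have mean modulus at most $C\eta\,t^{3/2}$ on $B_t$. Therefore
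\[
\Big|\int\xi F\Big|\leq C\eta\sum_{\substack{t\text{ dyadic}\\ r_*\leq t\leq1}}\Big(\frac{r_*}t+t^\alpha+t^{1/2}\Big)\leq C\eta .
\]

\smallskip
\emph{Step 3: conclusion.} Take $r=Rr_*$ in \eqref{e:mono}, divide by $M\eta$ and let $M\to\infty$. We obtain
\[
I_\psi(q,R)\leq0\qquad\text{for all }R\geq1\text{ and all $\psi$ as in Step 1}.
\]
For odd $\psi$ this involves only the odd part of $q$, which is a harmonic polynomial of degree at most three. Using $\pm\psi$, letting $R\to\infty$ and recalling \eqref{e:Ihom}, we see that its cubic part vanishes.

For $\psi_0$ the inequality involves only the even part of $q$. Suppose that this has frequency $3$ at infinity. Then a normalized blow-down $\hat q\not\equiv0$ satisfies $I_{\psi_0}(\hat q,1)\leq0$. By Proposition~\ref{p:thin}\,(iv) and odd reflection,
\[
\hat q=-|x_n|\big(T(y)-\tfrac16x_n^2\,\Delta T\big)
\]
for a quadratic form $T\not\equiv0$, and $T\geq0$ because $\hat q$ is superharmonic. The average of $\hat q$ over the orthogonal transformations of $y$ is thus a negative multiple of $\psi_0$. By \eqref{e:Ihom}, $I_{\psi_0}(\hat q,1)>0$, a contradiction. By Proposition~\ref{p:thin}, the even part of $q$ therefore grows at most quadratically.
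\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:growth}]
Only the smooth case is left. Fix $t_0\leq\eta$ so small that $\eta t_0^{-1/2}>C_0\max\{\theta(1),1\}$ for all normalized solutions. For $r\geq t_0$ the estimate follows from $\phi(r)\leq Cr^2$.

If $\phi(t_0)>\eta t_0^2$, then $t_0$ is good, and \eqref{e:good} covers all $r\leq t_0$. Otherwise Lemma~\ref{l:cubic} applies to $u_{t_0}$. For this solution $\phi(r)\leq r^3$ when $r\geq r_*$, while \eqref{e:good} holds when $r\leq r_*$.
\end{proof}

\section{Free boundary analysis}\label{s:fb}

We can now prove the main results. The blow-up is performed at the largest scale at which the sheet of the free boundary through the given point is still a flat graph, regardless of the other sheets nearby.

\begin{proof}[Proof of Theorem~\ref{t:main}]
We may assume that $u_j$ is normalized, $x_j=0$ and $\nu(0)=e_n$. By quadratic growth, the hypothesis becomes
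\[
k_j:=\sup_{B_1\cap\{x_n>0\}}|x|^{-\gamma}\,\big|u_j-\tfrac12x_n^2\big|\longrightarrow\infty .
\]

\emph{Step 1: choice of the scale.} Call $r\in(0,1]$ \emph{admissible} for $u_j$ if there is a union $D$ of connected components of $\{(u_j)_r>0\}\cap B_1$ such that
\[
0\in\partial D,\qquad\big\|(u_j)_r\,\chi_D-\tfrac12\langle e,x\rangle_+^2\big\|_1\leq\eps_0\quad\text{for some }|e|=1 .
\]
All small radii are admissible, since $0$ is regular. Choose an admissible $r_j$ larger than half the supremum of the admissible radii, with corresponding set $D_j$. Put $v_j:=(u_j)_{r_j}$.

As $\nabla v_j=0$ on $\partial D_j\cap B_1$, the function $v_j\chi_{D_j}$ solves the same equation as $v_j$ in $B_1$. Suppose it satisfies the hypothesis of Lemma~\ref{l:flat} with some $\tau\leq\eps_0$. Its normal at $0$ is $e_n$, because its blow-up lies below that of $v_j$. So $D_j=\{x_n>g_j(y)\}$ in $B_{1/4}$, and
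\begin{equation}\label{e:oneside}
\big|v_j-\tfrac12x_n^2\big|\leq C(\tau+r_j^{\gamma-2})|x|^\gamma\qquad\text{in }B_{1/8}\cap\{x_n>0\}.
\end{equation}
In $D_j$ this is \eqref{e:flat}. At the remaining points $0<x_n\leq g_j(y)\leq C(\tau+r_j^{\gamma-2})|y|^{\gamma-1}$, and $v_j\leq Cg_j^2(y)$ by Proposition~\ref{p:basic}.

With $\tau=\eps_0$, \eqref{e:oneside} and quadratic growth give $k_j\leq Cr_j^{2-\gamma}$. Hence $r_j\to0$, and $4r_j$ is not admissible. Along a subsequence, $v_j$ converges to a global solution $U$.

\smallskip
\emph{Step 2: $U$ is not a polynomial.} We take $\tau_j=1$. By \eqref{e:nondeg}, $\Lambda_{v_j}$ converges to $\Lambda_U$. The origin is regular for $U$, so Lemma~\ref{l:flat} applies to $v_j$ at a fixed small scale and gives the convergence of the graphs.

Suppose that $\Lambda_U$ is a half-space or a slab. Then $U$ is a half-space solution on the component of $\{U>0\}$ adjacent to $0$. A hyperplane in the interior of $\Lambda_U$ eventually lies, within $B_4$, in $\Lambda_{v_j}$. Taking for $D$ the part of $\{v_j>0\}$ on the side of the origin shows that $4r_j$ is admissible, which is false. By Theorem~\ref{t:EFW}, $\Lambda_U$ is a model quadric.

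\smallskip
\emph{Step 3: $U$ is a polynomial.} If $\{U>0\}\cap B_1$ were connected, $v_j\chi_{D_j}$ would subconverge to $U$ or to $0$. But no function invariant under $x\mapsto-x$ is $\eps_0$-close to $\frac12\langle e,x\rangle_+^2$. Hence $U\in\mathscr P$, and
\[
\tau_j:=\phi(v_j,1)\to0 .
\]
Let $P_j$ be the optimal polynomial for $v_j$ in $B_1$. The set $\{P_j>\tau_j\}\cap B_1$ has two components, both contained in $\{v_j>0\}$. For the reason just given, exactly one of them lies in $D_j$. Since $v_j\leq2\tau_j$ in between, the hypothesis of Lemma~\ref{l:flat} holds for $v_j\chi_{D_j}$ with $\tau=2\tau_j$. In particular, by \eqref{e:oneside},
\begin{equation}\label{e:Pj}
\big\|P_j-\tfrac12x_n^2\big\|_1\leq C(\tau_j+r_j^{\gamma-2}).
\end{equation}

We claim that $r_j^{\gamma-2}=o(\tau_j)$. If instead $\tau_j\leq Cr_j^{\gamma-2}$ along a subsequence, Proposition~\ref{p:growth} gives $\phi(u_j,r)\leq Cr^\gamma$ for $r\in[r_j,1]$. By \eqref{e:chain} and \eqref{e:Pj}, $\|u_j-\frac12x_n^2\|_r\leq Cr^\gamma$ in the same range. Together with \eqref{e:oneside}, this bounds $k_j$, a contradiction.

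Proposition~\ref{p:growth} now gives $\phi(v_j,R)\leq C\tau_jR^\sigma$ for $R$ in any bounded subset of $[1,\infty)$ and $j$ large, with $C$ independent of that subset. By \eqref{e:chain}, \eqref{e:Pj} and Lemma~\ref{l:lin}, along a subsequence
\[
\tau_j^{-1}\big(v_j-\tfrac12x_n^2\big)\to q,\qquad E_j:=\{(y,s):v_j(y,\tau_js)=0\}\to E(q),
\]
where $q$ is a thin solution with $|q|\leq C(1+|x|)^\sigma$. By the definition of $\tau_j$, $q\notin\mathscr T$. Since $v_j$ vanishes on the graph of $g_j$ and $|g_j|\leq C\tau_j$, we have $q=0$ on $\Pi\cap B_{1/8}$.

The odd part of $q$ is $x_n\ell(y)$ with $\ell$ affine. So the even part is nonzero. It is not harmonic, for otherwise it would have zero Cauchy data on $\Pi\cap B_{1/8}$. By Theorem~\ref{t:thin} it equals some $q_Q$, and by \eqref{e:hertz}
\[
E(q)=\big\{(y,s):\ (s+\ell(y))^2+Q(y)\leq0\big\}.
\]
If $Q$ were constant, $v_j$ would eventually vanish on $\{x_n=-\tau_j\ell(y)\}\cap B_4$. This hyperplane converges to $\Pi$, while $v_j\to\frac12x_n^2$. So $4r_j$ would be admissible, as in Step 2. Therefore $Q$ is not constant, and $E(q)$ is a model quadric.

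Finally, $Q$ is convex, nonpositive near $0$, and somewhere negative. So $Q<0$ near $0$, and there $\partial E(q)$ consists of two disjoint graphs. By Lemma~\ref{l:flat}, the functions $g_j/\tau_j$ are bounded in $C^{1,\alpha}$, and in $C^{2,\alpha}$ in the smooth case. Their limit parametrizes the upper graph, because $v_j>0$ just above the graph of $g_j$.

No other part of $\partial E_j$ approaches the origin. Indeed, take a small horizontal disc below the origin in the interior of $E(q)$; for large $j$ it lies in $E_j$. The restriction of $v_j$ to the layer between the corresponding disc and the graph of $g_j$, extended by zero, is a solution of size $O(\tau_j^2)$ in a fixed ball around $0$. By \eqref{e:nondeg} it vanishes in a smaller fixed ball.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:curv}]
Let $u_j$ be solutions, with coefficients satisfying the hypotheses uniformly, and let $x_j\in\Reg(u_j)\cap K$ satisfy $|\II(x_j)|\to\infty$. Then $k_{u_j}(x_j)\to\infty$, and Theorem~\ref{t:main} applies.

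The second fundamental form of a model quadric is nonnegative and nonzero at every point. Since $\partial E_j$ is tangent to $\{s=0\}$ at $0$, the map $(y,s)\mapsto r_j(y,\tau_js)$ multiplies its second fundamental form at $0$ by $\tau_j/r_j$. The map $\LL(x_j)O_j$ then acts by a positive factor and a uniformly bi-Lipschitz change of the tangential variables. By the $C^2$ convergence, $\II(x_j)/|\II(x_j)|$ subconverges to a nonnegative form.

It follows that for each $\eps>0$ there is $C_\eps$ such that
\[
|\II|\geq C_\eps\quad\Longrightarrow\quad\kappa_1\geq-\eps|\II| .
\]
At such points $|\II|\leq\sum_i|\kappa_i|\leq H+2n\eps|\II|$. The choice $\eps=\frac1{4n}$ proves (i). Item (ii) follows from (i) and the implication above.
\end{proof}

We end with two examples for $\Delta u=\chi_{\{u>0\}}$.

\begin{remark}\label{r:stretch}
Every ellipsoid is the coincidence set of a solution in $\R^n$. Take semi-axes $(r,\dots,r,r^{3/2})$ with $r\to0$. The curvatures at the poles equal $r^{-1/2}\to\infty$. Yet every limit of isotropic rescalings about a pole is a half-space, a slab, or a set without interior. So one cannot take $\tau_j=1$ in Theorem~\ref{t:main}.
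\end{remark}

\begin{remark}\label{r:hole}
For $n\geq3$ there is no a priori lower bound on $\kappa_1$. It suffices to consider $n=3$. By the Cauchy--Kovalevskaya theorem, applied on both sides, there is a rotationally symmetric solution $u^0$ in a small ball with $\Lambda_{u^0}=\{|x_3|\leq|y|^2\}$. Let $u^t$ be the solution with boundary values $u^0+t$, $t>0$. By comparison with small translates of $u^0$, the set $\Lambda_{u^t}$ is a compact subset of the interior of $\Lambda_{u^0}$. So it has a positive distance $d_t$ from the $x_3$-axis, and $d_t\to0$ as $t\to0$ by \eqref{e:nondeg}. For almost every $t$ the whole free boundary of $u^t$ is regular \cite[Theorem~1.1]{FRS}. Along a circle closest to the axis, one of its principal curvatures equals $-1/d_t$.
\end{remark}

\end{document}
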